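\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Chaos Processes over Convex Hulls\\ and the Restricted Isometry Property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
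We estimate suprema of chaos processes indexed by convex combinations of finitely many matrices, by a chaining argument in which all scales share one budget of relative entropy. It follows that an $m\times n$ partial random circulant matrix with an arbitrary fixed set of rows is a restricted isometry of order $s$ as soon as $m\gtrsim s(\log n+\log s\,(\log\log s)^2)$. For $s\le n^{1/(\log\log n)^2}$ this is the optimal order among all matrices. For random Gabor synthesis matrices we obtain $m\gtrsim s\log^2m$. Both conditions improve the bound $m\gtrsim s\log^2s\log^2n$ of Krahmer, Mendelson and Rauhut.
\end{abstract}

\section{Introduction and Main Results}

\subsection{Compressive sensing}

In compressive sensing one observes $\Phi x$, where $\Phi\in\C^{m\times n}$ has few rows and the unknown $x\in\C^n$ has at most $s$ nonzero entries. Let $D_{s,n}$ be the set of such vectors in the Euclidean unit ball. The quality of $\Phi$ is commonly measured by its restricted isometry constant
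\[
\delta_s=\sup_{x\in D_{s,n}}\big|\|\Phi x\|_2^2-\|x\|_2^2\big| .
\]
When $\delta_{2s}$ is below a suitable absolute constant, $\ell_1$-minimization recovers all $s$-sparse vectors stably. This requires $m\gtrsim s\log(en/s)$, and matrices with independent Gaussian entries achieve it with that many rows; see \cite{FR} for these facts.

Known guarantees for matrices that model physical measurements, or that can be applied quickly, usually carry further logarithms. For randomly sampled Fourier and Hadamard matrices, following work of Bourgain \cite{Bo} and of Haviv and Regev \cite{HR}, the sufficient condition was recently brought down to $m\gtrsim s\log(2s)\log(en/s)$ by Burstein, Iosevich and Krause \cite{BIK}. In the Walsh--Hadamard case this is sharp in a wide range of parameters \cite{BLLMR}. The present article concerns two other standard models, in which the rows are not independent.

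\subsection{Partial random circulant matrices}

Fix any $\Omega\subset\Z_n$ with $m$ elements. The partial circulant matrix generated by $\xi\in\C^n$ is the normalized, subsampled convolution
\[
(\Phi x)_\omega=\frac1{\sqrt m}\sum_{t\in\Z_n}\xi_{\omega-t}\,x_t,\qquad \omega\in\Omega .
\]
In this introduction $\xi$ is a Rademacher vector, that is, a vector of independent uniform signs.

\begin{Theorem}\label{thm:circ}
Let $\delta,\eta\in(0,1)$ and $\tau=\log(20s/\delta)$. If
\begin{equation}\label{eq:circ}
m\ge c\,\delta^{-2}s\,\big(\log(n/\eta)+\tau\log^2\tau+\tau\log(1/\delta)\big),
\end{equation}
where $c$ is an absolute constant, then $\Phi$ satisfies $\delta_s\le\delta$ with probability at least $1-\eta$.
\end{Theorem}

For fixed $\delta$ and $\eta$, condition \eqref{eq:circ} reads
\[
m\gtrsim s\,\big(\log n+\log s\,(\log\log s)^2\big).
\]
Thus, for $s\le n^{1/(\log\log n)^2}$ and for every $\Omega$, a random convolution needs no more rows than a Gaussian matrix, up to a constant. For $s\le n^{0.99}$ the condition is within a factor $(\log\log s)^2$ of the optimum. We do not know whether this last factor can be removed. Section~\ref{sec:circ} covers subgaussian generators, as well as Toeplitz matrices and convolutions on any finite group.

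To our knowledge, the best earlier condition for an arbitrary $\Omega$ is
\begin{equation}\label{eq:kmr}
m\gtrsim\delta^{-2}s\log^2s\log^2n,
\end{equation}
proved by Krahmer, Mendelson and Rauhut \cite{KMR}, who improved on \cite{RRT}. Their method has since been extended to heavier tails \cite{DSUW} and to group orbits \cite{GF}. More was known when $\Omega$ is itself random. For bounded generators and fixed $\delta$, Huang, Pang and Xu \cite{HPX} obtained $m\gtrsim s\log^2s\log n$ in that setting, which is still larger than our bound. Also for random $\Omega$, Mendelson, Rauhut and Ward \cite{MRW} established the robust null space property with $m\gtrsim s\log(en/s)$ if $s\lesssim\sqrt{n/\log n}$, and with about $s\log^2s\log\log s\log n$ rows for larger $s$. The first of these counts is smaller than ours in part of its range, but it does not give a restricted isometry.

By the theorem of Krahmer and Ward \cite{KW}, a matrix with $\delta_s\le\delta/4$ and $s\ge40\log(4|E|/\eta)$ preserves the squared norms on a finite set $E$ up to $1\pm\delta$, with probability $1-\eta$, after its column signs are randomized. This gives the following Johnson--Lindenstrauss embedding.

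\begin{Corollary}
Let $E\subset\R^n$ be finite, and assume \eqref{eq:circ} with $s=\lceil40\log(8|E|/\eta)\rceil$ and a larger absolute constant. Let $D$ be a diagonal matrix of independent random signs, independent of $\Phi$. With probability at least $1-\eta$, all $x\in E$ satisfy $\big|\|\Phi Dx\|_2^2-\|x\|_2^2\big|\le\delta\|x\|_2^2$.
\end{Corollary}

\subsection{Time-frequency structured random matrices}

The Gabor synthesis matrix $\Psi\in\C^{m\times m^2}$ generated by $\xi\in\C^m$, $m\ge2$, has as columns the normalized time-frequency shifts
\[
m^{-1/2}\big(e^{2\pi \mathrm{i} bz/m}\,\xi_{z-a}\big)_{z\in\Z_m},\qquad (a,b)\in\Z_m^2 .
\]

\begin{Theorem}\label{thm:gabor}
Let $\delta,\eta\in(0,1)$. If $m\ge c\,\delta^{-2}s\max\{\log^2m,\log(1/\eta)\}$, where $c$ is an absolute constant, then $\Psi$ satisfies $\delta_s\le\delta$ with probability at least $1-\eta$.
\end{Theorem}

The previous condition was again \eqref{eq:kmr}, with $n=m^2$; see \cite{KMR} and, for an earlier estimate, \cite{PRT}. Theorem~\ref{thm:gabor} removes the factor $\log^2s$. Its proof applies to every orthogonal basis of unitary matrices, and in that generality the order $s\log^2m$ is sharp. Indeed, we show in Section~\ref{sec:gabor} that it is necessary for the Gabor system of the group $\Z_2^r$ with a Gaussian generator. We make no claim of sharpness for $\Z_m$.

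\subsection{Suprema of chaos processes}

As observed in \cite{KMR}, both restricted isometry constants have the form
\[
C_\cA(\xi)=\sup_{A\in\cA}\big|\|A\xi\|_2^2-\|A\|_F^2\big|
\]
for a set of matrices $\cA$. Write $\|\cdot\|$ for the operator norm and $d_F(\cA)=\sup_{A\in\cA}\|A\|_F$. For symmetric $\cA$, the main estimate of \cite{KMR} is
\begin{equation}\label{eq:kmrchaos}
\E C_\cA(\xi)\lesssim\gamma_2(\cA)\big(\gamma_2(\cA)+d_F(\cA)\big),
\end{equation}
where $\gamma_2$ is Talagrand's functional for the operator norm. This functional adds up the contributions of all scales. The smaller functional $\gamma_{2,2}$, recalled in Section~\ref{sec:chaining}, takes their Euclidean norm instead. Our third result allows one to use $\gamma_{2,2}$ when $\cA$ lies in a convex hull.

\begin{Theorem}\label{thm:chaos}
Let $\cA\subset\conv\{U_1,\dots,U_N\}$, where $N\ge2$, $U_j\in\C^{m\times d}$ and $\|U_j\|\le1$. Put
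\[
\Gamma=\min\Big\{\gamma_{2,2}(\cA)+\sqrt{\log N}\,\log\log(16m),\ \sqrt{\log N\,\log(2m)}\Big\}.
\]
There is an absolute constant $C$ such that $\E C_\cA(\xi)\le C\,\Gamma(\Gamma+d_F(\cA))$ and, for $u\ge1$,
\[
\P\Big(C_\cA(\xi)>C(\Gamma+\sqrt u)\big(\Gamma+\sqrt u+d_F(\cA)\big)\Big)\le e^{-u}.
\]
\end{Theorem}

Because of the convexity assumption, this does not contain \eqref{eq:kmrchaos}. The second expression for $\Gamma$ yields Theorem~\ref{thm:gabor}. Theorem~\ref{thm:circ} needs a version of the first in which the matrices $U_j$ are disclosed gradually (Theorem~\ref{thm:main}).

The proof borrows several ideas. That one relative-entropy potential can pay for the approximations at all scales is the central idea of \cite{BIK}. It is related to Talagrand's growth functionals \cite{Ta} and to van Handel's treatment of convex sets \cite{vH}. In \cite{BIK} an approximation is described by listing the rows at which it was corrected. Such a list is not available for the operator norm, so we use entropy projections together with Maurey's empirical method \cite{Ca} and Fano's argument. Our splitting of a matrix according to its singular values is a matrix counterpart of the level sets in \cite{Bo,HR}. The terms that couple different levels are grouped dyadically, as in the Rademacher--Menshov theorem, and this is the source of the iterated logarithm. The use of decoupling follows \cite{KMR}.

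\section{Preliminaries}

\subsection{Chaining}\label{sec:chaining}

Subsets $T_r\subset\cA$, $r\ge0$, form an admissible sequence if $|T_0|=1$ and $|T_r|\le2^{2^r}$. With distances in the operator norm and infima over such sequences,
\[
\gamma_2(\cA)=\inf\sup_{A\in\cA}\sum_{r\ge0}2^{r/2}d(A,T_r),\qquad
\gamma_{2,2}(\cA)=\inf\sup_{A\in\cA}\Big(\sum_{r\ge0}2^{r}d(A,T_r)^2\Big)^{1/2};
\]
see \cite{Ta}. It will be easier to prescribe the precision of each step and to let the amount of information vary.

\begin{Definition}
A \emph{code} of depth $K$ on a finite set $T$ consists of partitions $\cP_1,\dots,\cP_K$ of $T$, each refining the previous one, and functions $h_k\ge0$ that are constant on the cells of $\cP_k$ and satisfy $\sum_{P\in\cP_k}e^{-h_k(P)}\le1$. Its \emph{cost} is
\[
\gamma=\max_{x\in T}\Big(1+\sum_{k=1}^K4^{-k}h_k(x)\Big)^{1/2}.
\]
An object depending on $x\in T$ is \emph{known at time $k$} if it is constant on the cells of $\cP_k$.
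\end{Definition}

The trivial code, with $\cP_k=\{T\}$ and $h_k=0$, has cost $1$. We use two elementary operations.

\emph{Refinement.} Suppose that each $x$ receives at time $k$ a label with a length $\ell_k(x)\ge0$. Assume that, once the cell of $\cP_k$ and the earlier labels are given, the length is a function of the label and the sum of $e^{-\ell_k}$ over the possible labels is at most $1$. Split the cells of $\cP_k$ according to the first $k$ labels, and replace $h_k$ by $h_k+\ell_1+\dots+\ell_k$. The result is a code whose cost $\gamma'$ satisfies
\begin{equation}\label{eq:refine}
\gamma'^2\le\gamma^2+\tfrac43\max_x\sum_k4^{-k}\ell_k(x).
\end{equation}

\emph{Union bound.} For $u\ge0$ let $H_k=h_k+2k+u$, so that
\begin{equation}\label{eq:union}
\sum_k4^{-k}H_k\le\gamma^2+u .
\end{equation}
Attach to each cell of each $\cP_k$ at most $k+2$ events, each failing with probability at most $e^{-H_k}$. Since $\sum_{k\ge1}(k+2)e^{-2k}<1$, all of them hold with probability at least $1-e^{-u}$.

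\begin{Lemma}\label{lem:gamma22}
For every finite $T\subset\cA$ and every $K$ there is a code on $T$ of cost $\lesssim1+\gamma_{2,2}(\cA)$, together with matrices $B_k$ known at time $k$, such that $\|A-B_k\|\le2^{-k}$ for all $A\in T$.
\end{Lemma}

\begin{proof}
Take a nearly optimal admissible sequence. Let $r_k$ be the first $r$ with $d(A,T_r)\le2^{-k}$, and let $B_k$ be a nearest point of $T_{r_k}$. Refine the trivial code by the labels $(r_k,B_k)$ with lengths $2^{r_k+1}$; this is allowed because $\sum_r(2/e^2)^{2^r}<1$. If $r_k=r\ge1$ then $2^{-k}<d(A,T_{r-1})$. Hence $\sum_k4^{-k}2^{r_k}\lesssim1+\sum_r2^rd(A,T_r)^2$.
\end{proof}

\subsection{Subgaussian random vectors}

We call $\xi\in\C^d$ an \emph{$L$-subgaussian generator} if its entries are independent, $\E\xi_i=0$, $\E|\xi_i|^2=1$, and $\P(|\xi_i|\ge t)\le2e^{-t^2/2L^2}$ for $t>0$. Throughout, $g$ and $g'$ are independent real standard Gaussian vectors. The following reduction combines standard inequalities and is proved in the appendix.

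\begin{Lemma}\label{lem:decouple}
For an $L$-subgaussian generator $\xi$, a finite set $\cA\subset\C^{m\times d}$ and $u\ge1$,
\[
\|C_\cA(\xi)\|_{L_u}\lesssim_L\Big\|\max_{A\in\cA}|\ip{Ag,Ag'}|\Big\|_{L_u}.
\]
\end{Lemma}

\subsection{Further probabilistic tools}

Gaussian concentration states that a $\sigma$-Lipschitz function $f$ satisfies $f(g)\le\E f(g)+\sigma\sqrt{2h}$ with probability at least $1-e^{-h}$, and that $\|f(g)-\E f(g)\|_{L_u}\lesssim\sigma\sqrt u$.

If $Z_1,\dots,Z_N\in\C^{m\times d}$ have norm at most $1$ and the $\epsilon_a$ are independent signs, then
\begin{equation}\label{eq:nck}
\E\Big\|\sum_{a\le N}\epsilon_aZ_a\Big\|\lesssim\sqrt{N\log(2m)}.
\end{equation}
This follows from the noncommutative Khintchine inequality \cite{LPP} with exponent $2\lceil\log(2m)\rceil$, because each $Z_a^*Z_a$ and $Z_aZ_a^*$ has rank at most $m$.

For probability vectors on a finite set $J$, let $D(q\|\nu)=\sum_jq_j\log(q_j/\nu_j)$. Relative entropy is additive on product measures. For $f\in\R^J$, $E\subset J$ and any partition $(J_l)$ of $J$, it obeys the following standard inequalities (see \cite[Chapter 4]{BLM}):
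\begin{gather}
\sum_jq_jf_j\le D(q\|\nu)+\log\sum_j\nu_je^{f_j},\label{eq:dv}\\
q(E)\log\frac1{\nu(E)}-\log2\le D(q\|\nu)\le\log\sum_j\frac{q_j^2}{\nu_j},\label{eq:fano}\\
\sum_lq(J_l)\,D\big(q(\cdot|J_l)\,\|\,\nu(\cdot|J_l)\big)\le D(q\|\nu).\label{eq:chain}
\end{gather}

\begin{Theorem}[Csisz\'ar \cite{Cs}]\label{thm:pyth}
Let $\mu$ be a positive probability vector and $\cC$ a nonempty closed convex set of probability vectors. Then $D(\cdot\|\mu)$ has a unique minimizer $\nu$ on $\cC$, and $D(q\|\nu)\le D(q\|\mu)-D(\nu\|\mu)$ for all $q\in\cC$.
\end{Theorem}

\subsection{Notation}

The sign $\lesssim$ hides an absolute constant, or one depending on the indicated subscripts. We write $[n]=\{1,\dots,n\}$ and $e_i$ for the coordinate vectors. Dependence on $x\in T$ is usually suppressed. Given the number of rows $m$, we fix
\[
K=2\lceil\log_4(2m)\rceil,\qquad\kappa=1+\lfloor\log_2K\rfloor .
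\]
Thus $2m\le2^K\le8m$, $K<2^\kappa$, and $\kappa\lesssim\log\log(16m)$. From now on all codes have depth $K$.

\section{Chaos Processes}

Consider a code of cost $\gamma$ on a finite set $T$, a finite set $J$ split into possibly empty levels $J_1,\dots,J_K$, and a positive probability vector $\mu$ on $J$. To each $x\in T$ attach a probability vector $p$ on $J$ and matrices $U_j\in\C^{m\times d}$ with $\|U_j\|\le1$. Set
\[
A^l=\sum_{j\in J_l}p_jU_j,\qquad A=\sum_{l=1}^KA^l,\qquad\cA=\{A(x):x\in T\}.
\]

\begin{Theorem}\label{thm:main}
Let $\Lambda\ge1$, and assume that for all $x\in T$ and $k,l\in[K]$:
\begin{itemize}
\item[\rm(H1)] $D(p\|\mu)\le\Lambda$;
\item[\rm(H2)] the matrices $U_j$, $j\in J_l$, are known at time $l$, and $\|A^l\|\le2^{1-l}p(J_l)^{1/2}$;
\item[\rm(H3)] $\|A-B_k\|\le2^{5-k}$ for a matrix $B_k$ known at time $k$.
\end{itemize}
Put $\Gamma=\gamma+\kappa\sqrt\Lambda$. Then for every $L$-subgaussian generator $\xi$ and every $u\ge1$,
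\begin{equation}\label{eq:main}
\|C_\cA(\xi)\|_{L_u}\lesssim_L(\Gamma+\sqrt u)\big(\Gamma+\sqrt u+d_F(\cA)\big).
\end{equation}
\end{Theorem}

Note that (H2) is automatic if $J=J_1$ and the $U_j$ do not depend on $x$. The proof rests on three lemmas. The first approximates $p$ at all scales for the price that Maurey's method would charge for a single scale.

\begin{Lemma}\label{lem:descent}
Consider a code of cost $\gamma$ and probability vectors $p=p(x)$ with $D(p\|\mu)\le\Lambda$, where $\Lambda\ge1$. Let $M\ge1$ be an integer. Suppose that a seminorm $\|\cdot\|_{(k)}$ on $\R^J$ and a closed convex set $\cQ_k$ of probability vectors are known at time $k$, and that
\begin{itemize}
\item[\rm(i)] $\|\cdot\|_{(k+1)}\ge\sqrt2\,\|\cdot\|_{(k)}$ and $\cQ_1\supset\dots\supset\cQ_K\ni p$;
\item[\rm(ii)] for $q\in\cQ_k$, the empirical measure $\hat q$ of $M4^k$ independent samples from $q$ satisfies $\E\|\hat q-q\|_{(k)}\le1$.
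\end{itemize}
Then there are a refinement of cost at most $(\gamma^2+40M\Lambda)^{1/2}$ and probability vectors $q_k$, known at time $k$ in the refinement, with the following property. Put $q_b=p$ for $b>K$ and $\phi_b=D(q_b\|\mu)$. Then for $a\in[K]$ and $b\ge a$,
\begin{equation}\label{eq:descent}
\|q_b-q_a\|_{(a)}\le12,\qquad D(q_b\|q_a)\le\phi_b-\phi_a .
\end{equation}
\end{Lemma}

\begin{proof}
Let $N_k=M4^k$. We begin with a packing estimate. For a probability vector $\nu$ and an integer $i\ge0$, consider points of
\begin{equation}\label{eq:ball}
\{q\in\cQ_k:\ N_kD(q\|\nu)\le i\}
\end{equation}
at mutual $\|\cdot\|_{(k)}$-distances greater than $4$. To each such point $z$ associate the set $E_z\subset J^{N_k}$ of samples whose empirical measure is within distance $2$ of $z$. These sets are disjoint. By (ii), $z^{\otimes N_k}(E_z)\ge1/2$, so \eqref{eq:fano} gives $\nu^{\otimes N_k}(E_z)\ge e^{-2i}/4$. Hence \eqref{eq:ball} has a $4$-net with at most $4e^{2i}$ points. Fix one for each $k$, $\nu$, $i$ and cell of $\cP_k$.

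Now fix $x$. The sets $\cC_k^*=\{q\in\cQ_k:\|q-p\|_{(k)}\le1\}$ decrease and contain $p$. Let $q_k^*$ minimize $D(\cdot\|\mu)$ on $\cC_k^*$, with minimal value $\phi_k^*$, and put $\phi_k^*=0$ for $k\le0$. The $\phi_k^*$ are nondecreasing and at most $\Lambda$.

We construct closed convex sets $\cC_k\supset\cC_k^*$ and let $q_k$ minimize $D(\cdot\|\mu)$ on $\cC_k$. Let $\cC_0$ be the whole simplex, so that $q_0=\mu$. At step $k$, put $i_k=\lceil N_kD(q_k^*\|q_{k-1})\rceil$. This is finite by Theorem~\ref{thm:pyth}, since $q_k^*\in\cC_{k-1}$. In the net for $\nu=q_{k-1}$ and $i=i_k$ choose $z_k$ with $\|z_k-q_k^*\|_{(k)}\le4$, and set
\[
\cC_k=\{q\in\cC_{k-1}\cap\cQ_k:\ \|q-z_k\|_{(k)}\le6\}.
\]
This set contains $\cC_k^*$, because $\cC_k^*$ has diameter at most $2$. Refine the code by the labels $(i_k,z_k)$ with lengths $3i_k+2$, which is allowed since $\sum_{i\ge0}4e^{2i}e^{-3i-2}<1$. Then $\cC_k$ and $q_k$ are known at time $k$. For $b\ge a$ we have $q_b\in\cC_a$, and \eqref{eq:descent} follows from the definition of $\cC_a$ and Theorem~\ref{thm:pyth}.

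It remains to bound the cost. For $k>8$, (i) gives $\|q_k-p\|_{(k-8)}\le12/16$, so $q_k\in\cC_{k-8}^*$. Therefore $\phi_k\ge\phi_{k-8}^*$ for all $0\le k\le K$, and
\[
D(q_k^*\|q_{k-1})\le\phi_k^*-\phi_{k-1}\le\phi_k^*-\phi_{k-9}^* .
\]
The right-hand sides sum to at most $9\Lambda$. Thus $\sum_k4^{-k}(3i_k+2)\le27M\Lambda+2$, and \eqref{eq:refine} completes the proof.
\end{proof}

The second lemma controls one step of a chain.

\begin{Lemma}\label{lem:step}
Fix vectors $b$ and $v_j$, $j\in J$, in $\R^d$ with $\|v_j\|_2\le\rho$, a probability vector $\nu$, and numbers $\varepsilon>0$, $h\ge1$. With probability at least $1-e^{-h}$, every probability vector $q$ with $\|\sum_jq_jv_j-b\|_2\le\varepsilon\rho$ satisfies
\[
\Big\langle\sum_jq_jv_j-b,\,g\Big\rangle\lesssim\rho\big(\sqrt{D(q\|\nu)}+\varepsilon\sqrt h\big).
\]
\end{Lemma}

\begin{proof}
Assume $\rho=1$. For an integer $i\ge1$, let $X_i$ be the supremum of the left-hand side over those $q$ in the statement with $D(q\|\nu)\le i\varepsilon^2$, if there are any. By \eqref{eq:dv} with $f_j=t\ip{v_j,g}$ and Jensen's inequality,
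\[
\E X_i\le\inf_{t>0}(i\varepsilon^2/t+t/2)=\varepsilon\sqrt{2i}.
\]
Moreover, $X_i$ is $\varepsilon$-Lipschitz in $g$. Hence $X_i\le\varepsilon\sqrt{2i}+\varepsilon\sqrt{2(h+i)}$ for all $i$, except with probability $\sum_{i\ge1}e^{-h-i}\le e^{-h}$. For a given $q$ one can take $i\le1+D(q\|\nu)/\varepsilon^2$.
\end{proof}

The third lemma is the main estimate. It concerns the Gaussian process that appears when one factor of the decoupled chaos is frozen.

\begin{Lemma}\label{lem:linear}
Assume {\rm(H1)} and {\rm(H2)} for real matrices of any size. Let $y_k$ and $b_k$ be real vectors known at time $k$. Suppose that for each $x$ the vectors $y_1,\dots,y_K$ are pairwise orthogonal and $\|A^*y_k-b_k\|_2\le c\,2^{-k}\|y_k\|_2$. Then, with $V=\max_x(\sum_k\|y_k\|_2^2)^{1/2}$,
\[
\E\max_{x\in T}\Big|\sum_{k=1}^K\ip{A^*y_k-b_k,g}\Big|\lesssim_c(\gamma+\kappa\sqrt\Lambda)\,V .
\]
\end{Lemma}

\begin{proof}
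For $a\in[K]$, let $\lambda(a)$ be the largest power of $2$ dividing $a$. Put
\[
I_a=(a-\lambda(a),a],\qquad a^+=a+\lambda(a),\qquad\rho_a^2=\sum_{k\in I_a}\|y_k\|_2^2 .
\]
For $1\le k\le r\le K$ there is exactly one $a$ with $k\in I_a$ and $a\le r<a^+$, namely the integer in $[k,r]$ with the largest $\lambda(a)$. Define linear maps on $\R^J$ by
\[
Y_kq=\sum_{l\le k}\sum_{j\in J_l}q_jU_j^*y_k,\qquad Z_a=\sum_{k\in I_a}Y_k .
\]
Both $Y_a$ and $Z_a$ are known at time $a$. We have $\|Y_ae_j\|_2\le\|y_a\|_2$ and, by orthogonality, $\|Z_ae_j\|_2\le\rho_a$. With the convention $0/0=0$, let
\[
\|q\|_{(k)}^2=\kappa\,4^{k-1}\sum_{a\le k}2^{a-k}\Big(\frac{\|Y_aq\|_2^2}{\|y_a\|_2^2}+\frac{\|Z_aq\|_2^2}{\rho_a^2}\Big).
\]
These seminorms are Euclidean, they grow by a factor at least $\sqrt2$, and $\|e_j\|_{(k)}^2\le\kappa4^k$. So Lemma~\ref{lem:descent} applies with $M=\kappa$ and $\cQ_k$ the whole simplex. It gives a refinement of cost $\gamma'\lesssim\gamma+\sqrt{\kappa\Lambda}$ and vectors $q_k$ with
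\begin{equation}\label{eq:prec}
\|Y_a(p-q_a)\|_2\le24\cdot2^{-a}\|y_a\|_2,\qquad\|Z_a(q_{a^+}-q_a)\|_2\le24\,\kappa^{-1/2}2^{-a}\rho_a .
\end{equation}
Write $y_{<l}=\sum_{k<l}y_k$. From $A^*y_k=Y_kp+\sum_{l>k}(A^l)^*y_k$ and $p-q_k=\sum_{r=k}^K(q_{r+1}-q_r)$ we obtain
\begin{equation}\label{eq:three}
\sum_k(A^*y_k-b_k)=\sum_k(Y_kq_k-b_k)+\sum_aZ_a(q_{a^+}-q_a)+\sum_l(A^l)^*y_{<l}.
\end{equation}
We pair each of the three sums with $g$ and use the union bound for the refined code. Put $G=(\gamma'^2+u)^{1/2}$.

The vector $Y_kq_k-b_k$ is known at time $k$. By \eqref{eq:prec}, (H2) and the hypothesis, its norm is $\lesssim_c2^{-k}\|y_k\|_2$. The Gaussian tail bound and \eqref{eq:union} show that the first sum contributes
\[
\lesssim_c\sum_k2^{-k}\sqrt{H_k}\,\|y_k\|_2\le GV .
\]

For the second sum, apply Lemma~\ref{lem:step} on each cell of time $a$ with $v_j=Z_ae_j$, $b=Z_aq_a$ and $\nu=q_a$. By \eqref{eq:descent} and \eqref{eq:prec}, the contribution is
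\[
\lesssim\sum_a\rho_a\Big(\sqrt{\phi_{a^+}-\phi_a}+\kappa^{-1/2}2^{-a}\sqrt{H_a}\Big).
\]
The function $\lambda$ takes $\kappa$ values on $[K]$. For each value, the intervals $I_a$ are disjoint, and so are the intervals $(a,a^+]$. Hence $\sum_a\rho_a^2\le\kappa V^2$ and $\sum_a(\phi_{a^+}-\phi_a)\le\kappa\Lambda$. By the Cauchy--Schwarz inequality, the last display is at most $(\kappa\sqrt\Lambda+G)V$.

For the third sum, let $w_l=p(J_l)$ and discard the levels with $w_l=0$. The vector $w_l^{-1}(A^l)^*y_{<l}$ is the mean of $v_j=U_j^*y_{<l}$ under $p(\cdot|J_l)$, and its norm is at most $V\min\{1,2^{1-l}w_l^{-1/2}\}$. Apply Lemma~\ref{lem:step} on each cell of time $l$ with $\rho=V$, $b=0$, $\nu=\mu(\cdot|J_l)$ and each of the $l$ values $\varepsilon=1,\frac12,\dots,2^{1-l}$. By \eqref{eq:chain}, the contribution is
\[
\lesssim V\sum_l\Big(w_l\sqrt{D\big(p(\cdot|J_l)\|\mu(\cdot|J_l)\big)}+\sqrt{w_l}\,2^{-l}\sqrt{H_l}\Big)\le(\sqrt\Lambda+G)V .
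\]

We have used at most $k+2$ events per cell of time $k$. So with probability at least $1-e^{-u}$, the inner product of \eqref{eq:three} with $g$ is $\lesssim_c(\gamma+\kappa\sqrt\Lambda+\sqrt u)V$ for all $x$. The same holds for $-g$, and integration in $u$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:decouple}, it suffices to bound $X=\max_x|\ip{Ag,Ag'}|$. Regard each matrix as a real-linear map $\tilde A:\R^{2d}\to\R^{2m}$. This preserves operator norms and multiplies $d_F$ by $\sqrt2$. Up to sign, the real and imaginary parts of $\ip{Ag,Ag'}$ are $\ip{\tilde A(g,0),\tilde A(g',0)}$ and $\ip{\tilde A(g,0),\tilde A(0,g')}$. By Jensen's inequality, filling the zero blocks with independent Gaussians only increases the moments of the maxima. We may therefore assume that the matrices are real and have at most $4^{k_0}$ rows, where $k_0=K/2$. Write $d_F=d_F(\cA)$ and $\Delta=d_F+\Gamma$, and note that $d_F\le2^{k_0}$.

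\smallskip\noindent\emph{Step 1: a decomposition of the range.}
For $1\le k<k_0$, let $F_k$ be the orthogonal projection onto the span of the left singular vectors of the matrices $B_l$, $l\le k$, with singular value greater than $2^{6-l}$. Put $F_0=0$, $F_{k_0}=I$ and $P_k=F_k-F_{k-1}$. The projections $P_1,\dots,P_{k_0}$ are mutually orthogonal and sum to $I$, and $P_k$ is known at time $k$. For $k<k_0$, Weyl's inequality and (H3) show that the rank $r_k$ of $P_k$ is at most the number of singular values of $A$ above $2^{5-k}$. Also $\|P_kB_{k-1}\|\le2^{7-k}$ for $k\ge2$, and $\|A\|\le1$. Consequently,
\begin{equation}\label{eq:proj}
\sum_k4^{-k}r_k\le d_F^2+1,\qquad\|P_kA\|\lesssim2^{-k}.
\end{equation}
Let $R_{-1}=A$ and, for $0\le i\le k_0$,
\[
R_i=\sum_{k=1}^{k_0}P_k(A-B_{k+i}),\qquad W_i=R_{i-1}-R_i .
\]
If $R\in\{R_{i-1},R_i\}$, then (H3) and \eqref{eq:proj} give
\begin{equation}\label{eq:block}
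\|P_kR\|\lesssim2^{-k-i},\quad\text{and}\quad P_kR=P_k(A-B)\text{ with $B$ known at time $k+i$}
\end{equation}
(for $R_{-1}$ take $B=0$). In particular, $P_kW_i$ is known at time $k+i$, has rank at most $r_k$, and has norm $\lesssim2^{-k-i}$.

\smallskip\noindent\emph{Step 2: the increments.}
By Gaussian concentration and the union bound, with probability at least $1-e^{-u}$ we have $\|P_kW_ig\|_2^2\lesssim4^{-k-i}(r_k+H_{k+i})$ for all $k$ and $x$. Summing over $k$ and integrating in $u$ gives $\E\max_x\|W_ig\|_2\lesssim2^{-i}\Delta+\gamma$. Now condition on $g$, and put $y_{k+i}=P_kW_ig$, the remaining $y$'s being zero. Then $\ip{W_ig,Rg'}=\sum_k\ip{R^*y_{k+i},g'}$, and Lemma~\ref{lem:linear} applies by \eqref{eq:block}. Thus
\begin{equation}\label{eq:incr}
\E\max_x|\ip{W_ig,Rg'}|\lesssim\Gamma(2^{-i}\Delta+\Gamma),\qquad R\in\{R_{i-1},R_i\}.
\end{equation}

\smallskip\noindent\emph{Step 3: the remainders.} We claim that
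\begin{equation}\label{eq:rem}
\E\max_x\|Rg\|_2\lesssim\Gamma+2^{-i}\Delta,\qquad R\in\{R_{i-1},R_i\}.
\end{equation}
Let $z_k$ run through a $\frac12$-net, of size at most $5^{r_k}$ and known at time $k$, of the unit sphere in the range of $P_k$ (with $z_k=0$ if $r_k=0$). Let $\alpha_k\in\{1,\frac12,\dots,2^{-k}\}$ be subject to $\sum_k\alpha_k^2\le5$. Rounding the numbers $\|P_kRg\|_2/\|Rg\|_2$ upwards shows that
\[
\|Rg\|_2\le2\max_{\alpha,z}\sum_k\ip{R^*\alpha_kz_k,g}.
\]
Lift the code to the finite set of triples $(x,\alpha,z)$, and add at time $k+i$ the label $(\alpha_k,z_k)$ with length $r_k\log5+\log(k+1)$. By \eqref{eq:refine} and \eqref{eq:proj}, the new cost is $\lesssim\gamma+2^{-i}\Delta$. Lemma~\ref{lem:linear} with $y_{k+i}=\alpha_kz_k$ proves \eqref{eq:rem}.

\smallskip\noindent\emph{Step 4: summation.}
Let $i_0\ge0$ be the least integer with $2^{-i_0}d_F\le\Gamma$. Then $i_0\le k_0$ and $(i_0+1)\Gamma\le2^{i_0}\Gamma\le2\Delta$. We have the identity
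\[
\ip{Ag,Ag'}=\sum_{i=0}^{i_0}\big(\ip{W_ig,R_{i-1}g'}+\ip{R_ig,W_ig'}\big)+\ip{R_{i_0}g,R_{i_0}g'}.
\]
Use \eqref{eq:incr} for the sum. For the last term use the Cauchy--Schwarz inequality, independence and \eqref{eq:rem}. This gives
\[
\E X\lesssim\Gamma\Delta+(i_0+1)\Gamma^2\lesssim\Gamma\Delta .
\]
Finally, let $f(g)=\max_x\|Ag\|_2$. This function is $1$-Lipschitz, and $\E f\lesssim\Delta$ by \eqref{eq:rem} with $i=0$. The variable $X$ is $f(g)$-Lipschitz in $g'$, and $\E_{g'}X$ is $(\E f)$-Lipschitz in $g$. Gaussian concentration yields
\[
\|X\|_{L_u}\lesssim\E X+\sqrt u\,\E f+\sqrt u\,\|f\|_{L_u}\lesssim\Gamma\Delta+\sqrt u\,\Delta+u,
\]
which implies \eqref{eq:main}.
\end{proof}

\begin{Corollary}\label{cor:hull}
Let $U_j\in\C^{m\times d}$, $j\in J$, be fixed matrices of norm at most $1$, and let $\Lambda\ge1$. Suppose that each element of $\cA$ has the form $\sum_jp_jU_j$ with $D(p\|\mu)\le\Lambda$. Then \eqref{eq:main} holds with $\Gamma=\sqrt{\Lambda\log(2m)}$.
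\end{Corollary}

\begin{proof}
By monotone convergence we may take $T=\cA$ finite. Apply Lemma~\ref{lem:descent} to the trivial code, with $\|q\|_{(k)}=2^k\|\sum_jq_jU_j\|$ and $\cQ_k$ the whole simplex. By symmetrization and \eqref{eq:nck}, condition (ii) holds with $M\lesssim\log(2m)$. The matrices $B_k=\sum_j(q_k)_jU_j$ satisfy (H3), and $\gamma^2\lesssim\Lambda\log(2m)$. Use Theorem~\ref{thm:main} with $J=J_1$, and note that $\kappa^2\lesssim\log(2m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
Take $J=J_1=[N]$, $\mu$ uniform and $\Lambda=\max\{1,\log N\}$. For the first value of $\Gamma$, the bound \eqref{eq:main} follows from Lemma~\ref{lem:gamma22} and Theorem~\ref{thm:main}, applied to finite subsets of $\cA$. For the second it follows from Corollary~\ref{cor:hull}. Markov's inequality gives the tail estimate.
\end{proof}

\section{The Restricted Isometry Property of Partial Random Circulant Matrices}\label{sec:circ}

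The only feature of a circulant matrix that we use is that no variable is repeated within a row or a column. Let $m\le n$, let $\chi:[m]\times[n]\to[d]$ be injective in each argument separately, and put
\[
\Phi_{\omega,t}=m^{-1/2}\,\xi_{\chi(\omega,t)} .
\]
This includes arbitrary row submatrices of circulant, Toeplitz and Hankel matrices, and of convolutions on any finite group. After deleting unused variables we may assume $d\le n^2$. The next result contains Theorem~\ref{thm:circ}.

\begin{Theorem}\label{thm:latin}
Let $\xi$ be an $L$-subgaussian generator. If \eqref{eq:circ} holds with a suitable constant $c$ depending only on $L$, then $\Phi$ satisfies $\delta_s\le\delta$ with probability at least $1-\eta$.
\end{Theorem}

Let $S_t$ be the $m\times d$ matrix with ones at the positions $(\omega,\chi(\omega,t))$ and zeros elsewhere. Then
\begin{equation}\label{eq:system}
\Phi x=m^{-1/2}\sum_{t=1}^nx_tS_t\xi,\qquad\|S_t\|\le1,\qquad\tr(S_t^*S_{t'})=m\,1_{\{t=t'\}}.
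\end{equation}
For any system satisfying \eqref{eq:system}, put $A(x)=(2s)^{-1/2}\sum_tx_tS_t$ and $\cA=\{A(x):x\in D_{s,n}\}$. Then $d_F(\cA)^2=m/(2s)$ and $\delta_s=(2s/m)\,C_\cA(\xi)$. Hence \eqref{eq:main} and Markov's inequality show that, for $u\ge1$,
\begin{equation}\label{eq:rip}
\delta_s\lesssim_L\sqrt{\frac{s(\Gamma^2+u)}m}+\frac{s(\Gamma^2+u)}m\qquad\text{with probability at least }1-e^{-u}.
\end{equation}
Let $\Theta=\{\pm1,\pm\mathrm i\}$. Splitting real and imaginary parts by sign, we write $x\in D_{s,n}$ as
\begin{equation}\label{eq:weights}
\frac{x_t}{\sqrt{2s}}=\sum_{\theta\in\Theta}a_{t,\theta}\,\theta,\qquad a_{t,\theta}\ge0,\qquad\sum_{t,\theta}a_{t,\theta}\le1,\qquad\sum_{t,\theta}a_{t,\theta}^2\le\frac1{2s}.
\end{equation}

Corollary~\ref{cor:hull} would now give $\Gamma^2\lesssim\log(2m)\log(en/s)$. To do better, we group the support of $x$ into clusters of columns that share a variable. Large clusters leave little freedom and so have small relative entropy. Small clusters have larger entropy, but for them \eqref{eq:nck} improves by a compensating factor. This improvement is the next lemma, which is proved in the appendix.

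\begin{Lemma}\label{lem:sparse}
Let $Z_1,\dots,Z_N$ be independent, identically distributed $m\times d$ matrices with entries of modulus at most $1$ and at most one nonzero entry in each row and column. Suppose that $\P(Z_1e_i\ne0)\le\beta$ for every $i$, where $1/N\le\beta\le K^{-4}$. Then, for independent signs $\epsilon_a$ that are independent of the $Z_a$,
\[
\E\Big\|\sum_{a\le N}\epsilon_aZ_a\Big\|\lesssim\sqrt N\Big(1+\frac K{\log(1/\beta)}\Big)^{1/2}.
\]
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{thm:latin}]
By \eqref{eq:circ} we have $s\le m$. We shall verify the hypotheses of Theorem~\ref{thm:main}, for an arbitrary finite $T\subset D_{s,n}$, with
\begin{equation}\label{eq:Gamma}
\Gamma^2\lesssim\log n+K\big(\kappa^2+\log(m/s)\big).
\end{equation}

\smallskip\noindent\emph{Step 1: clusters.}
The set $N_i=\{t:S_te_i\ne0\}$ of columns of $\Phi$ that contain $\xi_i$ has at most $m$ elements. Fix $x\in T$ and give $t$ the weight $\sum_\theta a_{t,\theta}$. While some of the support of $x$ remains, choose $i$ so that the remaining part of the support in $N_i$ has the largest weight. Remove that part and call it a cluster with center $i$. This produces at most $s$ clusters, with nonincreasing weights.

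A cluster has level $l<K$ if its weight lies in $(4^{-l},4^{1-l}]$, and level $K$ if its weight is at most $4^{1-K}$. Since $s\le4^K$, the numbers $n_l$ of clusters of level $l$ satisfy $n_l\le4^l$ and $\sum_l4^{-l}n_l\le2$. Refine the trivial code by disclosing at time $l$ the list of centers of level $l$, with length $(n_l+1)\log(2d)$. The squared cost is then $\lesssim\log(2n)$.

Let $J_l=\{l\}\times[4^l]\times[m]\times\Theta$, and add to $J_1$ one further index $o$. Consider $j=(l,b,v,\theta)$. Suppose that $b\le n_l$ and that the center $i$ of the $b$-th cluster of level $l$ satisfies $|N_i|\ge v$. Let $t$ be the $v$-th smallest element of $N_i$ and put $U_j=\theta S_t$. If moreover $t$ belongs to that cluster, put $p_j=a_{t,\theta}$. All other $U_j$ and $p_j$ are zero, except that $p_o$ is chosen to make $p$ a probability vector. Then $A(x)=\sum_jp_jU_j$, and the $U_j$ with $j\in J_l$ are known at time $l$.

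The first cluster of level $l$ was chosen with maximal weight. Therefore
\begin{equation}\label{eq:load}
p\big(\{j\in J_l:U_je_i\ne0\}\big)\le4^{1-l}\qquad\text{for all }i\in[d].
\end{equation}
So the absolute column sums of $A^l$ are at most $4^{1-l}$, while its absolute row sums are at most $p(J_l)$. Schur's test gives (H2). Condition (H1) holds with $\mu$ uniform and $\Lambda=\log|J|\lesssim K$.

\smallskip\noindent\emph{Step 2: groups of levels.}
Let $l_r=8\kappa2^r$ for $r\ge0$, and $l_{-1}=0$. Let $J^{(r)}$ consist of the indices $j\ne o$ whose level lies in $(l_{r-1},l_r]$. We keep only the nonempty groups, of which there are at most $\kappa$. Let $w_r$ be the least positive multiple of $1/\kappa$ with $w_r\ge p(J^{(r)})$, so that $\sum_rw_r\le2$. Disclose all the $w_r$ at time $1$, with length $\kappa\log\kappa$.

Define two probability vectors on $J^{(r)}\cup\{o\}$. The vector $p^{(r)}$ equals $p/w_r$ on $J^{(r)}$. The vector $\mu^{(r)}$ has mass $1/2$ at $o$ and is constant on $J^{(r)}$. Since $|J^{(r)}|\le6m4^{l_r}$, \eqref{eq:fano} and \eqref{eq:weights} give
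\begin{equation}\label{eq:Lr}
D(p^{(r)}\|\mu^{(r)})\le\Lambda_r:=\log\big(2+6\kappa^24^{l_r}m/s\big)\lesssim l_r+\log(m/s).
\end{equation}

\smallskip\noindent\emph{Step 3: approximation within a group.}
Fix $r$. Let $J^{(r)}_{\le l}$ be the part of $J^{(r)}$ of level at most $l$, and let $\beta_r=2^{-l_{r-1}}$. The seminorms
\[
\|q\|_{(k)}=2^k\max_{l\le k}\Big\|\sum_{j\in J^{(r)}_{\le l}}q_jU_j\Big\|
\]
and the sets of probability vectors
\[
\cQ_k=\Big\{q:\ q\big(\{j\in J^{(r)}_{\le k}:U_je_i\ne0\}\big)\le\beta_r\text{ for all }i\Big\}
\]
are known at time $k$. We have $p^{(r)}\in\cQ_K$. This is trivial for $r=0$, and for $r\ge1$ it follows from \eqref{eq:load} and $\frac43\kappa4^{-l_{r-1}}\le\beta_r$. Thus condition (i) of Lemma~\ref{lem:descent} holds.

For (ii), draw $N=M4^k$ independent indices $j_a$ from $q\in\cQ_k$. Put $Z_a=U_{j_a}$ if $j_a\in J^{(r)}_{\le k}$, and $Z_a=0$ otherwise. Symmetrize, condition on the indices, order them by level, and apply L\'evy's inequality. The result is
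\[
\E\|\hat q-q\|_{(k)}\le\frac{4\cdot2^k}N\,\E\Big\|\sum_{a\le N}\epsilon_aZ_a\Big\|.
\]
For $r=0$, \eqref{eq:nck} gives (ii) with $M=M_0\lesssim K$. Now let $r\ge1$. If $k\le l_{r-1}$, the seminorm vanishes. Otherwise $1/N\le\beta_r\le2^{-8\kappa}\le K^{-4}$, so Lemma~\ref{lem:sparse} applies. As $l_r/2=l_{r-1}<K$, it gives (ii) with $M=M_r\lesssim K/l_r$.

Apply Lemma~\ref{lem:descent} to the groups one after another, obtaining vectors $q_k^{(r)}$, and set
\[
B_k=\sum_rw_r\sum_{j\in J^{(r)}_{\le k}}(q_k^{(r)})_jU_j .
\]
This matrix is known at time $k$, and
\[
\|A-B_k\|\le12\cdot2^{-k}\sum_rw_r+\sum_{l>k}\|A^l\|\le26\cdot2^{-k},
\]
which proves (H3). By \eqref{eq:Lr}, the final cost satisfies
\[
\gamma^2\lesssim\log(2n)+\kappa\log\kappa+\sum_rM_r\Lambda_r\lesssim\log n+K\big(\kappa+\log(m/s)\big).
\]
Together with $\kappa^2\Lambda\lesssim\kappa^2K$, this is \eqref{eq:Gamma}. By monotone convergence, \eqref{eq:main} extends to all of $D_{s,n}$, so \eqref{eq:rip} holds with this $\Gamma$.

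\smallskip\noindent\emph{Step 4: the number of rows.}
Let $Q=\tau\log^2\tau+\tau\log(1/\delta)$, so that $Q\le2\tau^2$, and write $m=\delta^{-2}sQz$. By \eqref{eq:circ}, $z\ge c$, and we may assume $c\ge3$. Then
\[
K\lesssim\tau\log z,\qquad\kappa\lesssim\log\tau\,\log z,\qquad\log(m/s)\lesssim\big(\log\tau+\log(1/\delta)\big)\log z .
\]
Hence $\Gamma^2\lesssim\log n+Q\log^3z$. With $u=1+\log(1/\eta)$ we get
\[
\frac{s(\Gamma^2+u)}m\lesssim\delta^2\Big(\frac1c+\frac{\log^3z}z\Big).
\]
If $c$ is large enough in terms of $L$, then \eqref{eq:rip} gives $\delta_s\le\delta$.
\end{proof}

\section{Time-Frequency Structured Random Matrices}\label{sec:gabor}

The $m^2$ time-frequency shifts of a finite abelian group of order $m$ are unitary and pairwise orthogonal for the trace inner product, so they satisfy \eqref{eq:system}. Theorem~\ref{thm:gabor} is therefore a special case, with $n=m^2$, of the following statement.

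\begin{Theorem}\label{thm:system}
Let $\xi$ be an $L$-subgaussian generator, and let $S_1,\dots,S_n\in\C^{m\times d}$ and $\Phi$ satisfy \eqref{eq:system}. Let $s\le n$ and $\delta,\eta\in(0,1)$. If
\[
m\ge c\,\delta^{-2}s\max\{\log(2m)\log(en/s),\ \log(1/\eta)\},
\]
where $c$ depends only on $L$, then $\delta_s\le\delta$ with probability at least $1-\eta$.
\end{Theorem}

\begin{proof}
Take $J=([n]\times\Theta)\cup\{o\}$, $U_{t,\theta}=\theta S_t$ and $U_o=0$. Let $p_{t,\theta}=a_{t,\theta}$ as in \eqref{eq:weights}, with the remaining mass at $o$. Let $\mu$ have mass $1/2$ at $o$ and $1/(8n)$ at every other index. By \eqref{eq:fano}, $D(p\|\mu)\le\log(2+4n/s)$. The claim follows from Corollary~\ref{cor:hull} and \eqref{eq:rip}.
\end{proof}

This theorem also applies to the matrices of Section~\ref{sec:circ}, where it is better than Theorem~\ref{thm:latin} when $n/s$ is polylogarithmic in $n$. We finish by showing that both logarithms are needed in general. Let $m=2^r$ with $r\ge2$, and consider the time-frequency shifts of $\Z_2^r$,
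\[
(S_{a,b}h)(z)=(-1)^{b\cdot z}h(z+a),\qquad a,b,z\in\Z_2^r .
\]

\begin{Proposition}\label{prop:lower}
For this system and the generator $\xi=g$, with probability at least $1-\exp(-c\log^2m)$,
\[
1+\delta_s\ge c\,\frac{s\log^2m}m\qquad\text{for all }s\le m,
\]
where $c>0$ is an absolute constant. On this event, $\delta_s\le1$ forces $m\gtrsim s\log^2m$.
\end{Proposition}

\begin{proof}
To each of the $2^{\binom r2}$ forms $Q(z)=\sum_{i<j}c_{ij}z_iz_j$ over $\Z_2$ associate the unit vector $\psi_Q=m^{-1/2}((-1)^{Q(z)})_z$. A nonzero polynomial function of degree at most two is nonzero on at least a quarter of $\Z_2^r$, so these vectors are at mutual distance at least $1$. By Sudakov's minoration and Gaussian concentration, with the stated probability some $Q$ satisfies $\ip{g,\psi_Q}\gtrsim r$.

For every $a$ there is $b(a)$ with $Q(z+a)=Q(z)+b(a)\cdot z+Q(a)$. Hence $\psi_Q$ is an eigenvector, with eigenvalue $(-1)^{Q(a)}$, of the orthogonal matrix $S_{a,b(a)}$ and of its transpose. Choose any $s$ values of $a$, put $x_{a,b(a)}=s^{-1/2}(-1)^{Q(a)}$ for these, and let the other entries of $x$ vanish. Then $x$ is an $s$-sparse unit vector, and
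\[
\|\Phi x\|_2\ge\ip{\Phi x,\psi_Q}=\sqrt{s/m}\,\ip{g,\psi_Q}\gtrsim r\sqrt{s/m}.\qedhere
\]
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:decouple}}

We have
\[
\|A\xi\|_2^2-\|A\|_F^2=\sum_{i\ne j}\xi_i\overline{\xi_j}\ip{Ae_i,Ae_j}+\sum_i(|\xi_i|^2-1)\|Ae_i\|_2^2 .
\]
We use symmetrization \cite[Lemma 6.3]{LT} and the following comparison principle \cite[Lemma 4.6]{LT}. Let $(\zeta_i)$ and $(\zeta_i')$ be sequences of independent symmetric real variables with $\P(|\zeta_i|>t)\le C\,\P(|\zeta_i'|>t)$ for all $i$ and $t$, where $C\ge1$. Then $\|\sum_i\zeta_iv_i\|_{L_u}\le C\|\sum_i\zeta_i'v_i\|_{L_u}$ for vectors $v_i$ in any normed space.

By the decoupling inequality \cite[Theorem 2.4]{KMR}, the maximum over $\cA$ of the modulus of the off-diagonal sum has $L_u$-norm at most $4\|\max_A|\ip{A\xi,A\xi'}|\|_{L_u}$, where $\xi'$ is an independent copy of $\xi$. Split $\xi$ and $\xi'$ into real and imaginary parts. In each of the four resulting terms, symmetrization and comparison replace first one vector by $g$ and then the other by $g'$, at the price of a factor depending on $L$.

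For the diagonal sum, note that $\P(|g_ig_i'|>t)\ge\P(|g_i|>\sqrt t)^2\gtrsim e^{-2t}$. So symmetrization and comparison replace $|\xi_i|^2-1$ by $g_ig_i'$, again up to a factor depending on $L$. Finally, if $D_\epsilon$ is a diagonal matrix of independent signs, then
\[
\sum_ig_ig_i'\|Ae_i\|_2^2=\E_\epsilon\ip{AD_\epsilon g,AD_\epsilon g'}.
\]
Since $(D_\epsilon g,D_\epsilon g')$ has the law of $(g,g')$, Jensen's inequality completes the proof.\qed

\subsection{Proof of Lemma~\ref{lem:sparse}}

Let $X=\sum_a\epsilon_aZ_a$. Averaging over the signs gives
\[
\E\tr(XX^*)^K=\sum_{\omega=1}^m\ \sum_{a_1,\dots,a_{2K}}\E\ip{Z_{a_{2K}}Z_{a_{2K-1}}^*\cdots Z_{a_2}Z_{a_1}^*e_\omega,e_\omega},
\]
where the inner sum runs over the words in which every letter occurs an even number of times. Mark each position of such a word as a first, second or later occurrence of its letter. There are at most $9^K$ markings, and we fix one. It has $K-b$ first, $K-b$ second and $2b$ later occurrences for some $b\ge0$. Let $v$ be the number of first occurrences at even positions.

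Each factor maps a coordinate vector to a multiple, of modulus at most $1$, of a coordinate vector. When a letter $a$ first occurs at an even position, $Z_a$ is applied to such a vector and is independent of it. The result is then nonzero with conditional probability at most $\beta$. So each word contributes at most $\beta^v$ in modulus.

To count the words, suppose that there are $f$ first occurrences among the first $t$ positions. Then $f\le(t+1)/2+v$, and at least $t-f-2b$ of these positions are second occurrences. The number of letters seen exactly once so far is therefore at most $2f-t+2b\le1+2(v+b)$. This bounds the number of choices at a second occurrence. There are at most $N$ choices at a first occurrence and at most $K$ at a later one. Since $K^2/N\le K^2\beta\le\beta^{1/2}$, the marking contributes, for each $\omega$, at most
\[
N^{K-b}\big(1+2(v+b)\big)^KK^{2b}\beta^v\le N^K\sup_{z\ge0}\Big((1+2z)\beta^{z/(2K)}\Big)^K\le N^K\Big(1+\frac{2K}{\log(1/\beta)}\Big)^K .
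\]
Thus $\E\|X\|^{2K}\le m(9N)^K(1+2K/\log(1/\beta))^K$. The lemma follows because $m\le2^K$.\qed

\end{document}
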